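# Minimax rates for the jump activity index of Itô semimartingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact minimax rate for estimating the jump activity index $\beta$ of an Itô semimartingale from $n$ observations on a fixed interval, when the volatility and the jump intensity are unknown processes of regularity $H\in[0,1/2]$. For pure-jump processes the rate is $n^{-(1+H)/3}$. With a Brownian component it is $n^{-\beta(1+H)/(4+\beta)}$ if $H<\beta/4$, and $(\log n/n)^{\beta/4}$ otherwise. So the Lévy rates are attained under semimartingale volatility, but rough volatility makes the problem polynomially harder. We also determine the minimax rate for integrated volatility over the general class of Jacod and Reiß.

## 1. Introduction

### 1.1 Previous results

Todorov and Tauchen [16] used power variations to estimate the activity index $\beta$ of a pure-jump process. They obtained the rate $n^{-1/2}$ when the coefficients are Itô semimartingales and $\beta>\sqrt2$. Todorov [15] improved the method. For stable Lévy processes this rate is optimal [6].

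With a Brownian component, the known results are as follows.

- For locally bounded coefficients, Aït-Sahalia and Jacod [1] obtained $n^{-\beta/10}$. Jing, Kong, Liu and Mykland [11] improved this to $n^{-\beta/8}$. Both figures refer to tunings that do not depend on $\beta$.
- Reiß [14] obtained $n^{-\beta/4+\epsilon}$ for Lévy processes. Bull [7] obtained the same rate for nonparametric Itô semimartingale volatility.
- Mies [13] obtained $(\log n/n)^{\beta/4}$ for Lévy processes. Following the Fisher information computations in [2, 13], Bayraktar and Clément [4] proved this rate optimal and attained it for parametric stochastic differential equations.

To my knowledge, all known lower bounds for this problem come from Lévy submodels. It has remained open whether the Lévy rate is attainable with a Brownian component and nonparametric volatility, and whether the smoothness assumed in [7, 15, 16] is needed. We answer both questions.

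### 1.2 The model

We observe an Itô semimartingale $X$ at times $i\Delta$, $0\le i\le n$, where $\Delta=1/n$. Write $\Delta_iX=X_{i\Delta}-X_{(i-1)\Delta}$. The spot variance is $c_t$, and the jump compensator is $dt\,(F_t+F_t')(dz)$, where $F'_t$ is a signed measure and

$$F_t(dz)=(a_t^+1_{z>0}+a_t^-1_{z<0})|z|^{-1-\beta}dz,\qquad a_t^\pm\ge0 .$$

The drift $b_t$ is normalised so that the generator of $X$ is

$$\mathcal L_tf(x)=b_tf'(x)+\tfrac12c_tf''(x)+\int\big(f(x+z)-f(x)-z1_{|z|\le1}f'(x)\big)F_t(dz)+R_tf(x),$$

with $R_tf(x)=\int(f(x+z)-f(x))F_t'(dz)$. All coefficients are predictable and may depend on $X$ in any way.

Fix $B=[\beta_-,\beta_+]\subset(0,2)$, $H\in[0,1/2]$, and a constant $K$ that is large enough in terms of $B$. Call a process $V$ *$H$-regular* if

$$E\big(|V_t-V_s|-2K|t-s|^H\big)_+^2\le K|t-s|\qquad\text{for all }s,t. \tag{1}$$

For $H=0$, every process bounded by $K$ qualifies. For every $H$ and suitable $K$, (1) holds for bounded Itô semimartingales with bounded characteristics. It also holds for bounded Lipschitz functions of a fractional Brownian motion with Hurst index above $H$.

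**The class $\mathcal D(\beta,H)$** consists of all $X$ for which $c,a^+,a^-$ are $H$-regular and

$$|b_t|\le K,\qquad c_t\le K,\qquad K^{-1}\le a_t^++a_t^-\le K,\qquad |F_t'|(\{|z|>y\})\le Ky^{-\beta/2}\quad(0<y\le1).$$

For $H=0$ this is a bounded version of the setting of the central limit theorem in [1].

**The pure-jump class $\mathcal P(\beta,H)$** consists of those $X\in\mathcal D(\beta,H)$ for which $c=0$, $a^+=a^-$, the drift is $H$-regular, and $b=0$ if $\beta<1$. For $H=1/2$ it contains the bounded version of the model in [16].

### 1.3 New results

Define

$$r_n(\beta)=\begin{cases}\max\big\{n^{-\beta(1+H)/(4+\beta)},\ (\log n/n)^{\beta/4}\big\}&\text{for the class }\mathcal D,\\[2pt] n^{-(1+H)/3}&\text{for the class }\mathcal P.\end{cases}$$

For large $n$, the first term in the maximum dominates exactly when $H<\beta/4$.

**Theorem 1.** *Let $\mathcal C$ be $\mathcal D$ or $\mathcal P$. Then $r_n$ is the minimax rate, in the following sense.*

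*(a) There are estimators $\hat\beta_n$, depending only on $\mathcal C,H,K,B$, such that*

$$\lim_{M\to\infty}\limsup_{n\to\infty}\ \sup_{\beta\in B}\ \sup_{X\in\mathcal C(\beta,H)}P\big(|\hat\beta_n-\beta|>Mr_n(\beta)\big)=0 .$$

*(b) For each $\beta\in[\beta_-,\beta_+)$ there is $\kappa>0$ with the following property. For all large $n$ there are $X\in\mathcal C(\beta,H)$ and $X'\in\mathcal C(\beta+\kappa r_n(\beta),H)$ whose observations are within total variation distance $1/8$. Both have $b=0$ and $F'=0$.*

Part (a) replaces the rate $n^{-\beta/4+\epsilon}$ of [7] by the exact Lévy rate, and needs only $H\ge\beta/4$ to do so. Part (b) shows that this threshold is sharp. For merely bounded coefficients the optimal rates are $n^{-\beta/(4+\beta)}$ and $n^{-1/3}$. In the pure-jump case, every $H<1/2$ rules out the rate $n^{-1/2}$.

The pair in (b) depends on $n$, whereas the limit theorems in the literature concern one fixed process. The obstruction persists in that formulation.

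**Theorem 2.** *Let $\beta_0\in[\beta_-,\beta_+)$ and $H<\beta_0/4$. Let $\hat\beta_n$ be any estimators and let $\rho_n\downarrow0$. Then there are $\beta$ arbitrarily close to $\beta_0$ and a single process $X=\int\sqrt c\,dW+L\in\mathcal D(\beta,H)$, with $c$ continuous and $L$ a symmetric $\beta$-stable Lévy process, such that*

$$\limsup_{n\to\infty}P\big(|\hat\beta_n-\beta|\ge\rho_nr_n(\beta)\big)\ge1/4 .$$

Our last result concerns integrated volatility. Let $\mathcal S_A^r$ be the class of Itô semimartingales whose spot characteristics $(b_t,c_t,\nu_t)$ satisfy $|b_t|+c_t+\int(|z|^r\wedge1)\nu_t(dz)\le A$. For $r>1$, Jacod and Reiß [9] proved that the minimax rate for $\int_0^1c_t\,dt$ over the Lévy processes in this class is $(n\log n)^{-(2-r)/2}$. On the whole class they obtained the upper bound $n^{-(2-r)/2+\epsilon}$. Liu [12] recently raised the lower bound on the whole class to $n^{-(2-r)/2}$. We close the remaining gap.

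**Theorem 3.** *For $r\in[1,2)$ and $A>0$, the minimax rate for $\int_0^1c_t\,dt$ over $\mathcal S_A^r$ is $(\log n/n)^{(2-r)/2}$.*

We do not treat sharp constants or adaptation to unknown $H$.

### 1.4 Ideas and notation

Put $\gamma=2$ for $\mathcal D$ and $\gamma=\beta$ for $\mathcal P$. Counting the increments larger than $u$ gives a stochastic error $u^{\beta/2}$. The movement that follows a jump within its sampling interval distorts the count by a relative amount $\Delta u^{-\gamma}$. We show that all but a fraction $\Delta^H$ of this distortion can be removed. If volatility responds to recent returns, the remaining fraction can imitate a change of $\beta$. Balancing $u^{\beta/2}=\Delta^{1+H}u^{-\gamma}$ gives the new exponents.

Matching marginal laws by state-dependent volatility is in the spirit of Gyöngy [8]. Characteristics that react to the price within a sampling interval are also used by Liu [12]. Our estimator builds on the smooth counts of [11] and the multiscale weights of [7].

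We write $E_s=E(\cdot\mid\mathcal F_s)$. Constants in $\lesssim$ and $O(\cdot)$ do not depend on $n$, which is always taken large. A Lévy process $L$ has *exponent* $\psi$ if $Ee^{i\xi L_t}=e^{-t\psi(\xi)}$. Other notation is local to each section.

## 2. Lower bounds

### 2.1 Volatility that imitates a change of index

Let $\Theta=\xi\,d/d\xi$ and $\hat f(\xi)=\int e^{i\xi x}f(x)dx$.

**Lemma 4.** *Let $0<\alpha<2$, and suppose $|\Theta^j\hat f(\xi)|\le|\xi|^\alpha(1+|\xi|)^{-4}$ for $\xi\neq0$ and $0\le j\le3$. Then the inverse Fourier transform $f$ is continuous and $|f(x)|\le C_\alpha(1+|x|)^{-1-\alpha}$.*

*Proof.* Since $\hat f$ is integrable, $f$ is bounded and continuous. Split $\hat f$ by a smooth dyadic partition of unity. Integrating by parts zero or three times, the piece on $|\xi|\asymp2^k$ contributes at most $C2^{k(1+\alpha)}\min\{1,(2^k|x|)^{-3}\}$. The sum over $k\in\mathbb Z$ is $O(|x|^{-1-\alpha})$. ∎

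Assume $H\le\beta/(2\gamma)$, which is always true for $\mathcal P$. Fix $s>0$, with $s=1$ for $\mathcal P$. For $\kappa\in(0,1)$ put

$$u=\Delta^{\frac{2(1+H)}{2\gamma+\beta}},\qquad U=u\Delta^{-1/\gamma},\qquad\delta=\kappa u^{\beta/2},\qquad\varepsilon=\Delta^H,\qquad\lambda=s\Delta^{1-\beta/\gamma}.$$

For large $n$ we have $U\ge1$, $\lambda\le1$, $\delta\le\beta/4$, and

$$\delta U^\gamma=\kappa\varepsilon,\qquad \delta^2\lambda U^{-\beta}=s\kappa^2\Delta. \tag{2}$$

Let $T$ be the symmetric tent function on $[1/2,1]$ with height $4$. Its integral is $1$. Given a symmetric stable process $L$ of index $\beta^*$ and a continuous $\pi:\mathbb R\to[0,1]$, define

$$V_t=1+\varepsilon B_iT(nt-i)\quad\text{for }i\Delta\le t\le(i+1)\Delta,\qquad X=\begin{cases}\int\sqrt{2V}\,dW+L&\text{for }\mathcal D,\\ \int V^{1/\beta^*}dL&\text{for }\mathcal P.\end{cases}$$

Here $B_i\in\{0,1\}$ is a coin tossed at time $(i+\frac12)\Delta$ by means of an independent uniform variable. It equals $1$ with probability $\pi\big(\Delta^{-1/\gamma}(X_{(i+1/2)\Delta}-X_{i\Delta})\big)$. The definition is explicit, because $V=1$ on the first half of each interval. The process $V$ is continuous and adapted, $1\le V\le5$, and $|V_t-V_{t'}|\le16|t-t'|^H$.

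We compare two models.

- **Model 0.** $L$ has exponent $s|\xi|^\beta$, and $\pi$ is chosen below.
- **Model 1.** $L$ has exponent $su^\delta|\xi|^{\beta+\delta}$, and $\pi\equiv1/2$.

Since $u^\delta\to1$, for $s=1$ these belong to $\mathcal C(\beta,H)$ and $\mathcal C(\beta+\delta,H)$ respectively.

**Proposition 5.** *If $\kappa$ is small enough, then for all large $n$ one can choose $\pi$ so that the observations in the two models are within total variation distance $1/8$.*

*Proof.* In each model the variables $\Delta^{-1/\gamma}\Delta_iX$ are i.i.d. Let $p_0$ and $p_1$ be their densities. Put

$$\psi=\xi^21_{\gamma=2}+\lambda|\xi|^\beta,\qquad D=\lambda|\xi|^\beta(|U\xi|^\delta-1),\qquad w=\varepsilon|\xi|^\gamma,\qquad\varepsilon'=\varepsilon1_{\gamma=\beta}.$$

Let $p$ be the density with $\hat p=e^{-\psi/2}$. It is the density of a rescaled first-half increment in Model 0. We look for $\pi$ of the form $\frac12+h/p$. Conditioning on the first half and on the coin gives

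$$\hat p_0=\tfrac12e^{-\psi}(1+e^{-w})-e^{-\psi/2}(1-e^{-w})\hat h,\qquad \hat p_1=\tfrac12e^{-\psi}\big(e^{-D}+e^{-w-(1+\varepsilon')D}\big).$$

Therefore

$$\hat p_0-\hat p_1=e^{-\psi}DQ-e^{-\psi/2}(1-e^{-w})\hat h,\qquad Q=\frac12\int_0^1e^{-tD}dt+\frac{e^{-w}}2\int_0^{1+\varepsilon'}e^{-tD}dt .$$

Let $\chi$ be smooth and even, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Choose

$$\hat h=\chi(U\xi)\cdot\frac Dw\cdot\frac w{1-e^{-w}}\cdot Qe^{-\psi/2}.$$

The two characteristic functions then agree exactly for $|\xi|\ge2/U$:

$$\hat p_0-\hat p_1=(1-\chi(U\xi))\,e^{-\psi}DQ. \tag{3}$$

*Derivative bounds.* Below, $j\le3$, and constants do not depend on $\kappa$. We have $\Theta^jD=\lambda|\xi|^\beta\big((\beta+\delta)^j|U\xi|^\delta-\beta^j\big)$. The bracket is $O\big(\delta(1+|\log|U\xi||)\max\{1,|U\xi|^\delta\}\big)$. Hence

$$|\Theta^jD|\lesssim\begin{cases}\delta\lambda|\xi|^\beta|U\xi|^\gamma&\text{if }|U\xi|\ge1,\\ \delta\lambda U^{-\beta}|U\xi|^{3\beta/4}&\text{if }|U\xi|\le2.\end{cases} \tag{4}$$

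By (2) and (4), $\Theta^jD$ is bounded by a fixed polynomial in $|\xi|$. Since $D\ge-1$, so is $\Theta^jQ$. The same holds for $\Theta^j\big(w/(1-e^{-w})\big)$. Finally, $|\Theta^je^{-\psi/2}|$ is bounded by a fixed polynomial times $e^{-|\xi|^\gamma/2}$.

*The function $\pi$ takes values in $[0,1]$.* The first line of (4), together with (2), gives $|\Theta^j\hat h|\lesssim\kappa\lambda|\xi|^\beta(1+|\xi|)^{-4}$. The function $\hat h$ is real and even. By Lemma 4, $h$ is real and continuous, and

$$|h(x)|\lesssim\kappa\lambda(1+|x|)^{-1-\beta}.$$

The symmetric stable density at time $t$ is comparable to $\min\{t^{-1/\beta},t|x|^{-1-\beta}\}$, by scaling and the tail asymptotics in [5]. For $t\le1$ it is therefore at least a constant times $t(1+|x|)^{-1-\beta}$. Convolution with a fixed Gaussian density preserves this lower bound. Thus

$$\min\{p(x),(p*p)(x)\}\gtrsim\lambda(1+|x|)^{-1-\beta}.$$

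For small $\kappa$ we obtain $1/4\le\pi\le3/4$.

*Distance between the models.* Apply Lemma 4 to (3) in the variable $U\xi$, using the second line of (4). This gives

$$|p_0-p_1|(x)\lesssim\delta\lambda U^{-1-\beta}(1+|x|/U)^{-1-3\beta/4}.$$

Considering only the outcome $B_i=0$, we also have

$$p_0(x)\ge\tfrac14(p*p)(x)\gtrsim\lambda U^{-1-\beta}(1+|x|/U)^{-1-\beta}.$$

By (2),

$$\int\frac{(p_0-p_1)^2}{p_0}\lesssim\delta^2\lambda U^{-\beta}\int(1+|y|)^{-1-\beta/2}dy\lesssim\frac{\kappa^2}n .$$

The $\chi^2$-divergence between the two samples is thus at most $e^{C\kappa^2}-1$, which is small for small $\kappa$. ∎

This proves Theorem 1(b) for $\mathcal P$, and for $\mathcal D$ when $H<\beta/4$.

### 2.2 The remaining case of Theorem 1(b)

For $\mathcal D$ with $H\ge\beta/4$, Lévy processes suffice. This bound is known [4], and we include a short proof.

Let $u^2=\frac{2-\beta}4\Delta\log n$ and $\delta=\kappa r_n(\beta)\asymp\kappa u^{\beta/2}$. Consider a standard Brownian motion plus symmetric jumps with one of the Lévy densities

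$$\nu_0=|z|^{-1-\beta},\qquad\nu_1=u^\delta|z|^{-1-\beta-\delta},\qquad\nu_*=\max\{\nu_0,\nu_1\}.$$

The models $\nu_*$ and $\nu_1$ differ only in the Poisson process of jumps larger than $u$. Their squared Hellinger distance is at most $\int(\sqrt{\nu_*}-\sqrt{\nu_1})^2\lesssim\delta^2u^{-\beta}\lesssim\kappa^2$.

The model $\nu_*$ is the model $\nu_0$ plus an independent symmetric Lévy process $J$ with Lévy density $\nu_*-\nu_0$, supported in $[-u,u]$. Let $\phi$ be the standard normal density, and let $\phi_t$ be its convolution with the law of $J_{t\Delta}/\sqrt\Delta$. Convolution contracts Hellinger distance, so it suffices to show $n\|\sqrt{\phi_1}-\sqrt{\phi_0}\|_2^2\to0$.

Let $\mathcal A$ be the generator of $(J_{t\Delta}/\sqrt\Delta)_{t\ge0}$. Then $\partial_t\phi_t(x)=E(\mathcal A\phi)(x-J_{t\Delta}/\sqrt\Delta)$. Cauchy–Schwarz gives $\int(\partial_t\phi_t)^2/\phi_t\le\int(\mathcal A\phi)^2/\phi$. Moreover,

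$$\int\frac{(\phi(x+y)-\phi(x)-y\phi'(x))^2}{\phi(x)}dx=e^{y^2}-1-y^2\le y^4e^{y^2}.$$

Minkowski's inequality now yields

$$n\|\sqrt{\phi_1}-\sqrt{\phi_0}\|_2^2\le ne^{u^2/\Delta}\Big(\int z^2(\nu_*-\nu_0)dz\Big)^2\lesssim ne^{u^2/\Delta}\delta^2u^{4-2\beta}\lesssim n^{-(2-\beta)/4}\log^2n\to0.$$

Taking $\kappa$ small completes the proof of Theorem 1(b). ∎

### 2.3 Proof of Theorem 2

We superpose the construction of Section 2.1 along a sparse sequence $n_1<n_2<\cdots$, in which $2n_k$ divides $n_{k+1}$. Realise the stable processes $L^{\beta,s}$, with exponents $s|\xi|^\beta$, as integrals against one Poisson measure. They are then continuous in probability in $(\beta,s)$ at each fixed time.

A *layer* is a process $M^j[L]=\sigma_j\int\sqrt{2V^j}\,dW^j$, where $V^j$ is built on the $n_j$-grid as in Section 2.1. Its coin probabilities are a continuous function of the first-half increments of $L+\sigma_j\sqrt2\,W^j$. Each layer has its own independent Brownian motion and uniform variables. With one more independent Brownian motion $W^0$, put

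$$X^k=W^0+L^k+\sum_{1\le j\le k}M^j[L^k],\qquad L^k=L^{\beta_k,s_k},\qquad s_0=1.$$

We use two facts.

1. Fix finitely many layers. If a sequence of inputs converges in probability to $L$ at the grid points and midpoints, then with probability tending to one all coins agree with those produced by the input $L$.
2. For processes of the form $W^0+Y$ with $Y$ independent of $W^0$, convergence in probability on a fixed grid implies convergence in total variation on that grid. This follows from the $L^1$-continuity of translates of a Gaussian density.

Suppose $X^k$ has been built. Choose $\sigma_{k+1}\le2^{-k-1}$ small, and then $n_{k+1}$ large. Apply Proposition 5 with $\beta=\beta_k$ and $s=s_k\sigma_{k+1}^{-\beta_k}$, and multiply both models by $\sigma_{k+1}$. We obtain two candidates for

$$Z=L^{k+1}+M^{k+1}[L^{k+1}],$$

within distance $1/8$ on the $n_{k+1}$-grid. Their indices are $\beta_k$ and $\beta_k+\delta_{k+1}$, where $\delta_{k+1}=\kappa_{k+1}r_{n_{k+1}}(\beta_k)$ and $\kappa_{k+1}$ does not depend on $n_{k+1}$. For both candidates, $Z$ and $L^{k+1}$ are as close to $L^k$ in probability as we wish.

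By fact 1, we may feed $Z$ instead of $L^{k+1}$ into the first $k$ layers, at a cost of at most $1/16$ in total variation for each candidate. After this change, the observations of $X^{k+1}$ arise from those of $Z$ through the same Markov kernel for both candidates. So the two candidates for $X^{k+1}$ are within distance $1/4$. We choose one under which

$$P\big(|\hat\beta_{n_{k+1}}-\beta_{k+1}|\ge\delta_{k+1}/2\big)\ge3/8 .$$

Our choices can also ensure that $\delta_{k+1}\ge4\rho_{n_{k+1}}r_{n_{k+1}}(\beta_k)$, that $|s_{k+1}-s_k|\le2^{-k-2}$, and that $\delta_1$ is arbitrarily small. For $k\ge1$ we require in addition that $\delta_{k+1}\le\delta_k/5$ and, using fact 2, that $X^{k+1}$ and $X^k$ are within distance $2^{-k-3}$ on the $n_k$-grid.

Let $(\beta,s)=\lim(\beta_k,s_k)$, $L=L^{\beta,s}$, and $X=W^0+L+\sum_jM^j[L]$. The spot variance $c=1+2\sum_j\sigma_j^2V^j$ is continuous, at most $5$, and $H$-Hölder with constant at most $11$. Hence $X\in\mathcal D(\beta,H)$.

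By fact 1 and $\sum\sigma_j^2<\infty$, we have $X^k\to X$ in probability on every fixed grid. By fact 2, $X$ and $X^k$ are within distance $\sum_{l\ge k}2^{-l-3}\le1/8$ on the $n_k$-grid. Also $0\le\beta-\beta_k\le\delta_k/4$. So under $X$,

$$P(|\hat\beta_{n_k}-\beta|\ge\delta_k/4)\ge1/4\qquad\text{for every }k\ge1.$$

Since $r_n$ decreases in $\beta$, we have $\delta_k/4\ge\rho_{n_k}r_{n_k}(\beta)$. ∎

## 3. Upper bounds

All bounds in this section are uniform over $\beta\in B$ and over the class. We write $O_1(x)$ for a random variable whose $L^1$ norm is $O(x)$. Put $A_t=a_t^++a_t^-$ and $d_t=a_t^+-a_t^-$.

### 3.1 Multiscale counts

Fix a smooth even $g:\mathbb R\to[0,1]$ that equals $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Fix an integer $m\ge2$. The weights $w_j=(-1)^{j+1}\binom mj/j$ satisfy

$$\sum_{j=1}^mw_jj^k=1_{k=1}\qquad(1\le k\le m). \tag{5}$$

Let $\hat c_i\in[0,K]$ be $\mathcal F_{i\Delta}$-measurable. For a threshold $v$ and $0\le t\le m\Delta$, define

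$$f_{i,t}(x)=\int g\Big(\frac{x+y\,(v^2/(8\log n)-\hat c_it)^{1/2}}v\Big)\phi(y)\,dy .$$

Longer increments are smoothed less, by exactly the Gaussian variance they are estimated to contain. This is what allows a fixed $m$ to work down to $v\asymp\sqrt{\Delta\log n}$.

Let $J$ be one of $J_1=[0,\lfloor n/2\rfloor\Delta]$ and $J_2=[\lfloor n/2\rfloor\Delta,1]$. Define

$$N_J(v)=\sum_{i:\,[i\Delta,(i+m)\Delta]\subset J}Z_i,\qquad Z_i=\sum_{j=1}^mw_j\,f_{i,j\Delta}\big(X_{(i+j)\Delta}-X_{i\Delta}\big).$$

**Proposition 6.** *Let $u\in(0,1]$ be deterministic. Put $q=\Delta u^{-\beta}$ and $\theta=\Delta u^{-\gamma}$, and assume $\theta\le1$. For $\mathcal D$ assume $u^2\ge128Km\Delta\log n$. For $\mathcal P$ take $\hat c_i=0$. Put*

$$\eta_i=\theta|c_{i\Delta}-\hat c_i|+(q\theta)^{1/2}.$$

*Then there are a number $\mu\asymp1$ and a random variable $\Gamma$ with $|\Gamma|\lesssim u\theta^{1/2}$ such that, for every $\mathcal F_{\min J}$-measurable $v\in[u/2,2^{m+2}u]$,*

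$$v^\beta N_J(v)=\mu\int_JA_t\,dt+\frac\Gamma v+O_1\Big(u^{\beta/2}+\Delta^H\theta+\max_iE\eta_i^m\Big).$$

*Neither $\mu$ nor $\Gamma$ depends on $v$.*

*Proof.* Fix $i$. Write $s=i\Delta$ and $Y_t=X_{s+t}-X_s$ for $t\le m\Delta$, and drop the index $i$ from $f_{i,t},\hat c_i,\eta_i$. Note that $\Delta\le q\le\eta\lesssim\theta$.

**Step 1: the process.** Moving the truncation to level $u$ gives

$$\mathcal L_t=\tfrac12c_t\partial^2+b_t^u\partial+a_t^+\Lambda^++a_t^-\Lambda^-+R_t,$$

where $b_t^u=b_t-d_t\int_u^1z^{-\beta}dz$ and

$$\Lambda^\pm h(x)=\int_0^\infty\big(h(x\pm z)-h(x)\mp z1_{z\le u}h'(x)\big)z^{-1-\beta}dz.$$

Put $\|h\|_*=\max_{j\le2}u^j\|h^{(j)}\|_\infty$. Splitting the integrals at $|z|=u$ gives

$$\Delta\|\Lambda^\pm h\|_\infty\lesssim q\|h\|_*,\qquad\Delta\|R_th\|_\infty\lesssim qu^{\beta/2}\|h\|_* . \tag{6}$$

Let $\delta_t$ be the sum of $|V_{s+t}-V_s|$ over $V=c,a^+,a^-$, and also over $V=b$ in the case $\mathcal P$. By (1),

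$$\delta_t\le C\Delta^H+\delta_t',\qquad E\delta_t'^2\lesssim\Delta. \tag{7}$$

For $\mathcal D$ we have $\int_u^1z^{-\beta}dz\lesssim u^{-\beta/2}$. For $\mathcal P$ we have $b^u=b$, which vanishes unless $\beta\ge1$. In both cases,

$$\Delta|b_t^u|/u\lesssim(q\theta)^{1/2},\qquad\Delta|b^u_{s+t}-b^u_s|/u\lesssim\theta(\delta_t+u^{\beta/2}). \tag{8}$$

Conditionally on $\mathcal F_s$, the four parts of $Y_t$ satisfy the following bounds.

- A jump larger than $u$ occurs with probability $O(q)$.
- The compensated smaller jumps have variance $O(qu^2)$.
- The squared drift is $O(qu^2)$, by (8) and because $\int_{|z|\le u}|z|\,|F'_t|(dz)\lesssim u^{1-\beta/2}$.
- The continuous martingale part has variance $O(\theta u^2)$. Its absolute value exceeds $u/8$ with probability at most $2\Delta$, by the exponential martingale inequality.

With $\omega(x)=1_{|x|>u/4}+q$, it follows that

$$E_s\omega(Y_t)+E_s\omega(Y_t)^2\lesssim q,\qquad E_s\big[(Y_t/u)^2\wedge1\big]\lesssim\theta. \tag{9}$$

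**Step 2: the test functions.** We have $\partial_tf_t=-\frac12\hat cf_t''$. The Gaussian shift in the definition of $f_t$ exceeds $v/2$ in absolute value with probability at most $2\Delta$. Hence, for each fixed $j\ge0$,

$$|f_t^{(j)}(x)|\lesssim u^{-j}(1_{|x|>u/4}+\Delta). \tag{10}$$

Freeze the coefficients at time $s$ by putting

$$G=\tfrac12(c_s-\hat c)\partial^2+b_s^u\partial+a_s^+\Lambda^++a_s^-\Lambda^-,\qquad h_{k,t}=(\Delta G)^kf_t .$$

All these operators commute. Expand $(\Delta G)^k$. Each differential factor is local and costs $O(\eta)$, by (8). Each factor $\Delta\Lambda^\pm$ costs $O(q)$ in supremum norm, by (6). Apply (10) to the terms containing only differential factors, and the supremum bounds to the other terms. For $1\le k\le m+1$ this gives

$$|h_{k,t}^{(j)}(x)|\lesssim u^{-j}\eta^{k-1}(\theta1_{|x|>u/4}+q). \tag{11}$$

We also need an expansion of $\Lambda^\pm f_t$ near zero. Write $f_0(x)=g_n(x/v)$, where $g_n$ is even and depends only on $n$. Define

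$$\mu=\int_0^\infty(g_n(z)-g_n(0))\frac{dz}{z^{1+\beta}},\qquad\mu'=\int_0^\infty(g_n'(z)-z1_{z\le1}g_n''(0))\frac{dz}{z^{1+\beta}}.$$

The derivatives of $g_n$ are uniformly bounded and $g_n\to g$, so $\mu\asymp1$ and $\mu'=O(1)$. By scaling and (10),

$$\Lambda^\pm f_0(0)=\mu v^{-\beta},\qquad(\Lambda^\pm f_0)'(0)=\pm\mu'v^{-\beta-1}+O(\Delta u^{-\beta-1}).$$

Since $\|f_t-f_0\|_*\lesssim\theta$, Taylor's formula and (6) give

$$\Delta\Lambda^\pm f_t(y)=\Delta\mu v^{-\beta}\pm\Delta\mu'v^{-\beta-1}y1_{|y|\le u}+O\big(q[\theta+(y/u)^2\wedge1]\big). \tag{12}$$

We also have $h_{0,0}(0)=O(\Delta)$ and $h_{1,0}(0)=\Delta\mu v^{-\beta}A_s+O(\Delta)$.

**Step 3: expansion in time.** Write $\mathcal L_{s+t}-\frac12\hat c\,\partial^2=G+D_t$, so that

$$D_t=\tfrac12(c_{s+t}-c_s)\partial^2+(b_{s+t}^u-b_s^u)\partial+\sum_\pm(a_{s+t}^\pm-a_s^\pm)\Lambda^\pm+R_{s+t}.$$

Put $M_k(t)=E_sh_{k,t}(Y_t)$ and $e_k(t)=\Delta E_s[D_th_{k,t}(Y_t)]$. By Itô's formula,

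$$M_k(t)=h_{k,0}(0)+\frac1\Delta\int_0^t(M_{k+1}+e_k)(r)\,dr .$$

Iterating for $k=0,\dots,m$ gives, for $j\le m$,

$$M_0(j\Delta)=\sum_{k=0}^m\frac{j^k}{k!}h_{k,0}(0)+\frac1\Delta\int_0^{j\Delta}e_0\,dt+O\Big(\frac1\Delta\int_0^{m\Delta}\Big(|M_{m+1}|+\sum_{k=1}^m|e_k|\Big)dt\Big). \tag{13}$$

By (9) and (11), $|M_{m+1}|\lesssim q\eta^m$.

To bound the $e_k$, put

$$\mathcal E_t=\theta(\delta_t+u^{\beta/2})\,\omega(Y_t)+q\delta_t\big[\theta+(Y_t/u)^2\wedge1\big]+qu^{\beta/2}.$$

By (8), (10) and (11), the first term of $\mathcal E_t$ bounds the differential part of $\Delta D_th_{k,t}(Y_t)$. By (6), the third term bounds the part involving $R$. For $k\ge1$ we have $\|h_{k,t}\|_*\lesssim\theta$, so the second term bounds the part involving $\Lambda^\pm$. For $k=0$ we use (12) for that part. Thus $|e_k(t)|\lesssim E_s\mathcal E_t$ for $k\ge1$, and

$$e_0(t)=\Delta E_s\Big[\mu v^{-\beta}(A_{s+t}-A_s)+\mu'v^{-\beta-1}(d_{s+t}-d_s)Y_t1_{|Y_t|\le u}\Big]+O(E_s\mathcal E_t).$$

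By (7), (9) and Cauchy–Schwarz,

$$E\mathcal E_t\lesssim q\Delta^H\theta+(\Delta q)^{1/2}+q\Delta^{1/2}+qu^{\beta/2}\lesssim q(\Delta^H\theta+u^{\beta/2}).$$

The last step uses $(\Delta q)^{1/2}=qu^{\beta/2}$ and $q\le1$.

**Step 4: summation.** Apply the weights (5) to (13). Since $\Delta\le qu^{\beta/2}$, we obtain

$$E_sZ_i=\mu v^{-\beta}E_sI_i+v^{-\beta-1}\Gamma_i+O_1\big(q[u^{\beta/2}+\Delta^H\theta+E\eta_i^m]\big), \tag{14}$$

where

$$I_i=\sum_jw_j\int_0^{j\Delta}A_{s+t}\,dt,\qquad\Gamma_i=\mu'\sum_jw_j\int_0^{j\Delta}E_s\big[(d_{s+t}-d_s)Y_t1_{|Y_t|\le u}\big]dt .$$

Put $\Gamma=\sum_i\Gamma_i$. It does not involve $v$, and $|\Gamma|\lesssim u\theta^{1/2}$ by (9). Since $\sum_jjw_j=1$, we have $\sum_iI_i=\int_JA_t\,dt+O(\Delta)$.

Finally, let $\zeta_i=Z_i-\mu v^{-\beta}I_i$. By (9) and (10), $E\zeta_i^2\lesssim q$. The variables $\zeta_i-E_{i\Delta}\zeta_i$ are orthogonal at lags of $m$ or more. So their sum has $L^2$ norm $O(\sqrt{nq})=O(u^{-\beta/2})$. Summing (14) over $i$ and multiplying by $v^\beta$ proves the proposition. ∎

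### 3.2 Preliminary estimates

Define $\ell(x,y)$ as $\log_2(x/y)$ projected onto $B$ if $x,y>0$, and as $\beta_-$ otherwise.

**The index.** Take $\hat c_i=0$ and set

$$\tilde\beta=\ell\big(N_{J_1}(n^{-1/4}),\,N_{J_1}(2n^{-1/4})\big).$$

Apply Proposition 6 with $u=n^{-1/4}$. Then $\eta_i\lesssim\theta\le n^{-1/2}$, so $\tilde\beta-\beta=O_P(n^{-\beta/8})$. Hence the event

$$\Omega_n=\{|\tilde\beta-\beta|\le n^{-\beta_-/16}\}\in\mathcal F_{\min J_2}$$

has probability tending to one.

**The spot variance.** Define the symbol $\psi_t$ by $\mathcal L_te^{i\xi x}=-\psi_t(\xi)e^{i\xi x}$. Let $\xi$ and $\psi^\circ$ be $\mathcal F_t$-measurable, with $\operatorname{Re}\psi^\circ\ge0$. Itô's formula applied to $r\mapsto e^{-(t+\Delta-r)\psi^\circ}e^{i\xi(X_r-X_t)}$ gives

$$\big|E_te^{i\xi(X_{t+\Delta}-X_t)}-e^{-\Delta\psi^\circ}\big|\le E_t\int_t^{t+\Delta}|\psi_r(\xi)-\psi^\circ|\,dr. \tag{15}$$

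For the class $\mathcal D$ and $i\Delta\in J_2$, we use a local characteristic function as in [10]. Let $k=\lceil\sqrt n\rceil$. Let $\hat\varphi_i$ be the projection of

$$k^{-1}\sum_{l=i-k+1}^i\cos(\Delta_lX/\sqrt\Delta)$$

onto $[e^{-K/2},1]$, and put $\hat c_i=-2\log\hat\varphi_i$.

Let $t_0=(i-k)\Delta$. The bounds (6) and (8), taken at $u=\sqrt\Delta$, give

$$|\Delta\psi_r(\Delta^{-1/2})-c_{t_0}/2|\lesssim|c_r-c_{t_0}|+\Delta^{(2-\beta)/4}.$$

By (1) and boundedness, $E|c_r-c_{t_0}|^m\lesssim(k\Delta)^{Hm}+k\Delta$ for $t_0\le r\le i\Delta$. Apply (15) to the conditional means of the cosines, and Burkholder's inequality to their martingale part. This yields

$$E|\hat c_i-c_{i\Delta}|^m\lesssim\Delta^{m/4}+\Delta^{Hm/2}+\Delta^{1/2}+\Delta^{m(2-\beta)/4}. \tag{16}$$

### 3.3 Proof of Theorem 1(a), except for $\mathcal P$ with $H=1/2$

Put

$$u(\beta)=\begin{cases}\max\{\Delta^{2(1+H)/(4+\beta)},\,(128Km\Delta\log n)^{1/2}\}&\text{for }\mathcal D,\\ \Delta^{2(1+H)/(3\beta)}&\text{for }\mathcal P.\end{cases}$$

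With $u=u(\beta)$, we have $\Delta^H\theta+\Delta^{1/2}\lesssim u^{\beta/2}\asymp r_n(\beta)$.

Choose $m\ge8/\beta_-$, depending only on $H$ and $B$, so large that $\max_iE\eta_i^m\lesssim\Delta^{1/2}$ on $J_2$. This is possible in each case.

- For $\mathcal P$ with $H<1/2$, we have $\eta_i=\theta=\Delta^{(1-2H)/3}$.
- For $\mathcal D$ with $H=0$, we have $\eta_i\lesssim\theta\le\Delta^{\beta/(4+\beta)}$.
- For $\mathcal D$ with $H>0$, we have $\eta_i\le|\hat c_i-c_{i\Delta}|+\Delta^{(2-\beta)/4}$, and (16) applies.

The term $\Gamma/v$ comes from asymmetry of the jumps. We remove it by extrapolating in the threshold. Define

$$N^*(v)=\sum_{l=0}^m\binom ml(-1)^{m-l}2^{l(1+\tilde\beta)}N_{J_2}(2^lv),\qquad\hat\beta_n=\ell\big(N^*(\hat u),N^*(2\hat u)\big),\qquad\hat u=u(\tilde\beta).$$

On $\Omega_n$ we have $|\log(\hat u/u)|\lesssim|\tilde\beta-\beta|\log n\to0$. Apply Proposition 6, replacing $\hat u$ by $u$ outside $\Omega_n$. On $\Omega_n$, for $v\in\{\hat u,2\hat u\}$, we get

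$$v^\beta N^*(v)=(2^{1+\tilde\beta-\beta}-1)^m\mu\int_{J_2}A_t\,dt+(2^{\tilde\beta-\beta}-1)^m\frac\Gamma v+O_1(r_n(\beta)).$$

The first term is bounded away from zero and is the same for both values of $v$. The second is $O(n^{-m\beta_-/16})=O(\Delta^{1/2})$. Hence $N^*(\hat u)/N^*(2\hat u)=2^\beta+O_P(r_n(\beta))$, uniformly over the class. ∎

### 3.4 The class $\mathcal P$ with $H=1/2$

Here we estimate the logarithm of the characteristic function through its power series. Let $m_n=\lceil\log_2n\rceil$, and put

$$\Pi_{l,k}=\prod_{j=1}^k(1-e^{i\xi\Delta_{l+j}X}),\qquad S(\xi)=\sum_{l=\lfloor n/2\rfloor}^{n-m_n}\sum_{k=1}^{m_n}\frac{\operatorname{Re}\Pi_{l,k}}k .$$

Set $\hat\xi=(\kappa n)^{1/\tilde\beta}$ for a small constant $\kappa$, and $\hat\beta_n=\ell(S(2\hat\xi),S(\hat\xi))$. We work on $\Omega_n$ with $\xi\in\{\hat\xi,2\hat\xi\}$, so that $\Delta\xi^\beta\asymp\kappa$.

With $C_\beta=\int(1-\cos z)|z|^{-1-\beta}dz$, the symbol is

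$$\psi_t(\xi)=C_\beta a_t^+\xi^\beta-ib_t\xi+O(\xi^{\beta/2}).$$

Fix $s=l\Delta$. Let $\psi^\circ=C_\beta a_s^+\xi^\beta-ib_s\xi$ and $\varphi=e^{-\Delta\psi^\circ}$. Since $b=0$ for $\beta<1$, we can choose $\kappa$ so that $\Delta|\psi_t|\le1/8$ and $\Delta|\psi^\circ|\le1/8$. Then $|1-\varphi|\le1/8$. Also, (15) with $0$ in place of $\psi^\circ$ shows that each factor of $\Pi_{l,k}$ has conditional second absolute moment at most $1/4$. Hence $\|\Pi_{l,k}\|_2\le2^{-k}$.

Let $\epsilon_k=\varphi-E_{s+(k-1)\Delta}e^{i\xi\Delta_{l+k}X}$. By (15) and (1), $\|\epsilon_k\|_2\lesssim(k\Delta)^{1/2}$. Iterating the identity

$$E_s\Pi_{l,k}=(1-\varphi)E_s\Pi_{l,k-1}+E_s[\Pi_{l,k-1}\epsilon_k]$$

gives $E_s\Pi_{l,k}=(1-\varphi)^k+O_1(k^{3/2}2^{-k}\Delta^{1/2})$. Moreover, $\sum_{k\le m_n}(1-\varphi)^k/k=\Delta\psi^\circ+O(\Delta)$.

For fixed $k$, the variables $\Pi_{l,k}-E_{l\Delta}\Pi_{l,k}$ are orthogonal at lags of $k$ or more. So their sum over $l$ has $L^2$ norm $O(2^{-k}\sqrt{nk})$. Altogether,

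$$S(\xi)=C_\beta\,\xi^\beta\,\Delta\sum_la^+_{l\Delta}+O_1(\sqrt n).$$

The main term is of order $n$. Hence $S(2\hat\xi)/S(\hat\xi)=2^\beta+O_P(n^{-1/2})$. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 3

### 4.1 Upper bound

Let $v^2=8A\Delta\log n$. Let $f(x)=v^2k(x/v)$, where $k$ is smooth, compactly supported and equal to $x^2$ on $[-1,1]$. We use the smoothly truncated realized variance $\hat C=\sum_if(\Delta_iX)$.

We have $|f|\lesssim v^2$, $|f'|\lesssim v$ and $|f''|\lesssim1$. Treating $|z|\le v$, $v<|z|\le1$ and $|z|>1$ separately, and using $r\ge1$, we get

$$|f(y+z)-f(y)-z1_{|z|\le1}f'(y)|\lesssim v^{2-r}(|z|^r\wedge1).$$

So the generator of any $X\in\mathcal S_A^r$ satisfies $|\mathcal L_tf(y)-c_t|\lesssim1_{|y|>v}+v^{2-r}$.

Let $Y_t=X_t-X_{\lfloor nt\rfloor\Delta}$. Splitting the jumps at size $v$, as in the proof of (9), gives $P(|Y_t|>v)\lesssim\Delta v^{-r}\lesssim v^{2-r}$. By Itô's formula on each sampling interval, $\hat C-\int_0^1c_t\,dt$ equals $\int_0^1(\mathcal L_tf(Y_t)-c_t)dt$ plus a martingale term of variance $O(v^2)$. Hence

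$$E\Big|\hat C-\int_0^1c_t\,dt\Big|\lesssim v^{2-r}+v\lesssim(\log n/n)^{(2-r)/2}.$$

### 4.2 Lower bound

We show that a continuous martingale with bounded volatility can imitate jumps of size of order $\sqrt{\Delta\log n}$.

Choose an integer $m$ with $(m+1)(1-r/2)>1$, and then $\kappa>0$ with $2m^2\kappa^2<1-r/2$. Choose $\sigma>0$ with $64\sigma^2+\sigma^r\le A$. Put $a=\kappa\sqrt{\log n}$.

Let $X^1=\sigma(W+J)$, where $J$ is compound Poisson with symmetric jumps $\pm a\sqrt\Delta$ at total rate $(a\sqrt\Delta)^{-r}$. Then $X^1\in\mathcal S_A^r$, and its integrated volatility is $\sigma^2$. The mean number of jumps per sampling interval is $\lambda=a^{-r}\Delta^{1-r/2}$.

Let $S$ be the sum of the jump signs in one interval if that interval has at most $m$ jumps, and let $S=0$ otherwise. Then $|S|\le m$, $P(S\ne0)\le\lambda$ and $ES^2\sim\lambda$. Let $N$ be an independent standard normal variable. Since $n\lambda^{m+1}\to0$, the increments of $X^1$ are within total variation distance $o(1)$ of i.i.d. copies of $\sigma\sqrt\Delta(N+aS)$.

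Let $p$ and $\bar P$ be the density and upper tail function of $N+aS$, and let $\bar\Phi$ be the normal tail function. We use the standard bounds $(1+x)/2\le\phi(x)/\bar\Phi(x)\le1+x$ for $x\ge0$. We claim that

$$\bar P(x)\le8p(x)/(1+x)\qquad(x\ge0). \tag{17}$$

For $x\le2ma$, the choice of $\kappa$ gives $\lambda\le\bar\Phi(x)$. Thus $\bar P(x)\le2\bar\Phi(x)$, while $p(x)\ge\phi(x)/2$, and (17) follows. For $x\ge2ma$, we have $x-aS\ge x/2$, so $\bar\Phi(x-aS)\le2\phi(x-aS)/x$. Taking expectations gives (17) again.

Let $Q$ be the odd increasing map such that $Q(N)$ has the law of $N+aS$. For $y\ge0$ put $x=Q(y)$. Shifting a centred normal variable decreases the probability of $[-x,x]$, so $\bar P(x)\ge\bar\Phi(x)$ and hence $y\le x$. By (17),

$$Q'(y)=\frac{\phi(y)}{\bar\Phi(y)}\cdot\frac{\bar P(x)}{p(x)}\le8 .$$

As in Bass's embedding [3], we can write $Q(W_1)=\int_0^1E_t[Q'(W_1)]\,dW_t$, and the integrand lies in $[0,8]$. Concatenate $n$ independent copies of this martingale, scaling time by $\Delta$ and space by $\sigma\sqrt\Delta$. The result is a continuous martingale $X^0\in\mathcal S_A^r$ whose observations are within distance $o(1)$ of those of $X^1$.

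The integrated volatility of $X^0$ is an average of $n$ bounded i.i.d. variables with mean $\sigma^2(1+a^2ES^2)$. It therefore exceeds that of $X^1$ by

$$\sigma^2a^2\lambda(1+o(1))+O_P(n^{-1/2})=\sigma^2\kappa^{2-r}(\log n/n)^{(2-r)/2}(1+o_P(1)).$$

Under one of the two models, any estimator errs by at least a third of $\sigma^2\kappa^{2-r}(\log n/n)^{(2-r)/2}$ with probability at least $1/2-o(1)$. ∎
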